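\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=3cm]{geometry}
\allowdisplaybreaks

\def\pr{\mathbb{P}}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\lam{\lambda}
\def\eps{\varepsilon}
\def\bX{\mathbf{X}}
\def\bT{\mathbf{T}}
\def\bv{\mathbf{v}}
\def\vol{\operatorname{vol}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title[The equation of state in high dimensions]{On the equation of state of hard spheres\\ and spherical codes in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that hard spheres in dimension $d$ obey the equation of state $p=\rho+\rho^2/2$, with an exponentially small error, up to packing density $0.153\,d\cdot 2^{-d}$. This confirms in that range a prediction of Frisch, Rivier and Wyler. We prove the same for spherical caps, and so determine the exponential rate of the probability that random points form a kissing configuration or a spherical code. We also show that hard spheres in equilibrium have left this liquid branch by density $(\frac12+o(1))\,d\log d\cdot 2^{-d}$, which is half the density predicted for the ideal glass transition.
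\end{abstract}

\maketitle

\section{Introduction}

\subsection{Hard spheres}

Jenssen, Joos and Perkins~\cite{JJP18,JJP19} obtained lower bounds for kissing numbers, spherical codes and sphere packings by showing that a random packing, drawn from a Gibbs measure, is dense. Their method bounds the density of this random packing from one side. Here we determine it.

Let $v_d$ be the volume of the unit ball in $\R^d$. The \emph{hard sphere model} at fugacity $z$ is a Poisson process of intensity $z/v_d$ in a box, conditioned on all distances being at least $1$. Write $Z_L(z)$ for its partition function in $[0,L]^d$. The \emph{pressure}
\[
p_d(z)=\lim_{L\to\infty}\frac{v_d}{L^d}\log Z_L(z)
\]
exists and is convex in $\log z$~\cite{Ruelle}. The \emph{density} $\rho_d(z)$ is its derivative with respect to $\log z$; at a corner we allow any value between the two one-sided derivatives. In these units the spheres cover a fraction $2^{-d}\rho_d(z)$ of space, and Minkowski's bound corresponds to density $1$.

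Frisch, Rivier and Wyler~\cite{FRW} predicted that as $d\to\infty$ only the second virial coefficient survives (see also~\cite{FP}):
\begin{equation}\label{eqMF}
z=\rho e^{\rho},\qquad p=\rho+\rho^2/2 .
\end{equation}
This is the liquid on which the mean-field theory of the glass transition is built~\cite{PZ}. The densities of interest there, and in the packing problem, are of order $d$ and above, where $z$ is exponentially large. The Mayer series diverges already at $z$ of order $1$.

Let $W$ be the Lambert function, so that $W(z)e^{W(z)}=z$. Our main result establishes~\eqref{eqMF} up to densities of order $d$.

\begin{theorem}\label{thmSpheres}
Let $\kappa_0=\frac12\log(e/2)$ and fix $0<x<\kappa_0$. There is $c>0$ such that, uniformly for $0<z\le e^{xd}$,
\[
\rho_d(z)=W(z)+O(e^{-cd}),\qquad p_d(z)=\rho_d(z)+\tfrac12\rho_d(z)^2+O(e^{-cd}).
\]
\end{theorem}

The constant $\kappa_0$ is approximately $.1534$. It exceeds $\log(2/\sqrt3)\approx .1438$, so the bound $\rho_d(z)\ge(1+o(1))d\log(2/\sqrt3)$ of~\cite{JJP19} is asymptotically exact at the fugacity $z=(2/\sqrt3)^d$ used there.

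\subsection{Spherical codes}

Fix $\theta\in(0,\pi/2)$. A spherical code of angle $\theta$ is a subset of the unit sphere $S_{d-1}\subset\R^d$ whose points are pairwise at angle at least $\theta$. Kissing configurations are the case $\theta=\pi/3$. Let $s_d(\theta)=(\sin\theta)^{d}e^{o(d)}$ be the normalized area of a cap of angular radius $\theta$. Let $\alpha_d^\theta(\lam)$ be the expected size of a Poisson process of total intensity $\lam$ on $S_{d-1}$, conditioned on being a code of angle $\theta$. This is the \emph{hard cap model} of~\cite{JJP18}.

Section~1.3 of~\cite{JJP18} asks how plentiful large codes are. Let $P_n$ be the probability that $n$ independent uniform points form a code of angle $\theta$. If the pairs behaved independently, then $\frac1n\log P_n$ would be close to $-n s_d(\theta)/2$. To state the range in which we prove this, put
\begin{equation}\label{eqKappa}
a=\frac{1-\sin\theta}{2\sin\theta},\qquad
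R(a)=(1+a)\log(1+a)-a\log a,\qquad
\kappa_\theta=\frac{R(a)+\log\sin\theta}{2}.
\end{equation}
Here $R(a)$ is the exponent in the basic upper bound of Kabatyanskii and Levenshtein~\cite{KL}, and $-\log\sin\theta$ is the exponent in the covering lower bound $1/s_d(\theta)$. Thus $\kappa_\theta>0$ is half the gap between them.

\begin{theorem}\label{thmCaps}
Fix $\theta\in(0,\pi/2)$ and $0<x<\kappa_\theta$, and write $s=s_d(\theta)$. There is $c>0$ such that, uniformly for $0<\lam\le e^{xd}/s$ and $1\le n\le xd/s$,
\[
s\cdot\alpha_d^\theta(\lam)=W(\lam s)+O(e^{-cd}),\qquad
\frac1n\log P_n=-\frac{ns}{2}+O(e^{-cd}).
\]
\end{theorem}

For kissing configurations $\kappa_{\pi/3}\approx.0672$. The configurations found in~\cite{JJP18} have size about $c_*d/s$, where $c_*=\log\frac{3}{2\sqrt2}\approx.0589$, so they lie in our range. The estimate given there is $\frac1n\log P_n\ge-(1+o(1))c_*d$. Theorem~\ref{thmCaps} shows that the true value at this size is $-c_*d/2$.

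\subsection{Higher densities}

The predicted value remains a lower bound much further, up to the size of the codes of Campos, Jenssen, Michelen and Sahasrabudhe~\cite{CJMS}.

\begin{theorem}\label{thmCount}
Fix $\theta\in(0,\pi/2)$ and $\eps\in(0,1/2)$. If $d$ is large and $ns_d(\theta)\le(\frac12-\eps)d\log d$, then
\[
\frac1n\log P_n\ge-\frac{ns_d(\theta)}2-2 .
\]
\end{theorem}

The proof applies equally to hard spheres on a torus. For hard spheres, something different happens just past this point.

\begin{theorem}\label{thmFreeze}
Uniformly for $\log z\ge\frac12d\log d+2d\log\log d$, we have
\[
\rho_d(z)\ge d^{2-o(1)}\qquad\text{and}\qquad p_d(z)\le 1+\rho_d(z)\log z .
\]
\end{theorem}

At the start of this range,~\eqref{eqMF} predicts density $(\frac12+o(1))d\log d$. The true density is larger by a factor of at least $d^{1-o(1)}$. The ratio $2(p-\rho)/\rho^2$ also separates the two regimes. It tends to $1$ for $1\le z\le e^{xd}$ by Theorem~\ref{thmSpheres}, and to $0$ in the range of Theorem~\ref{thmFreeze} as long as $\log z\le d^{2-\eps}$. In this asymptotic sense the system freezes. Mean-field theory places the ideal glass transition on the branch~\eqref{eqMF} at $\rho\sim d\log d$~\cite{PZ,IZ}. By Theorem~\ref{thmFreeze}, that point is not an equilibrium state in any large dimension.

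We do not improve the known lower bound on the kissing number, and we do not prove a phase transition in any fixed dimension. A factor of order $\log d$ also separates the ranges of $\log z$ in Theorems~\ref{thmSpheres} and~\ref{thmFreeze}. This gap is tied to the packing problem itself. As we show in Section~\ref{secFreeze}, proving Theorem~\ref{thmSpheres} for every constant $x$ would prove that the optimal packing density is $2^{-d+o(d)}$.

\subsection{Method of proof}

The key step is Theorem~\ref{thmUpper} below, an inequality valid in every dimension and at every fugacity. It says that the pressure exceeds the value~\eqref{eqMF} by at most $\eta z$, where $-\eta$ is the least normalized eigenvalue of the exclusion operator. To prove it, we repeatedly decide whether a point of large degree is occupied. This gives a differential inequality with a delay for the largest partition function of a set of given measure, and the liquid pressure turns out to be a supersolution.

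The matching lower bound comes from the local experiment of~\cite{JJP18}, with the errors kept exponentially small. For Theorem~\ref{thmCount} we count the outcomes of a nibble. For Theorem~\ref{thmFreeze} we show that Klartag's dense lattices~\cite{Klartag} can be chosen with few near-contacts. Each sphere can then move a distance of about $d^{-1/2}$, rather than the obvious $d^{-1}$, and this is the source of the constant $\frac12$.

\subsection{Related work}

The closest result is due to G\"obel, Jenssen, Michelen, Pappik, Perkins and Schiller~\cite{GJMPPS}, building on Kondratiev, Kuna and Ohlerich~\cite{KKO}. They prove uniqueness of the Gibbs measure, analyticity of the pressure and rapid mixing for hard spheres up to $z=e^{(\kappa_0+o(1))d}$. Their threshold is given by the same eigenvalue as ours. To our knowledge the pressure and the density had not been determined at any exponentially large fugacity. Perkins~\cite{Perkins} proved upper bounds of birthday type on $P_n$ for hard spheres at much lower densities, and showed that they fail at high density in dimension $24$. A phase transition is known in the hyperbolic plane~\cite{BMP}.

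Several ideas below are borrowed. Branching on a vertex of large degree is the method of Kleitman and Winston~\cite{KW}, which Alon and R\"odl~\cite{AR} combined with eigenvalue bounds. Rearrangement was brought into the argument of~\cite{JJP18} by Gil Fern\'andez, Kim, Liu and Pikhurko~\cite{GKLP}, and the lower bound on the density in Theorem~\ref{thmLower} is, to leading order, implicit in their work. The nibble in Section~\ref{secCount}, including its one-sided concentration bound, follows~\cite{CJMS}; the count is what we add. The random ellipsoid in Section~\ref{secFreeze} is Klartag's, and we add the estimate on near-contacts. Denser lattices than his are now known~\cite{AGZ,GGS}, but we do not need them.

\section{The two models}

We treat caps and spheres together. Let $(\Omega,\mu)$ be one of the following probability spaces, with the uniform measure.
\begin{itemize}
\item The sphere $S_{d-1}$. Here $u\sim v$ means $\langle u,v\rangle>\cos\theta$, and we set $\kappa=\kappa_\theta$ and $b=\frac12\log(1+\cos\theta)$.
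\item The torus $\R^d/L\Z^d$ with $L\ge4$. Here $u\sim v$ means that the distance is less than $1$, and we set $\kappa=\kappa_0$ and $b=\frac12\log2$.
\end{itemize}
Let $N(v)=\{u:u\sim v\}$ and $s=\mu(N(v))$. In both cases $s$ is at most exponentially small in $d$. Constants may depend on $\theta$, $x$ and $\eps$, but never on $L$. In asymptotic statements $d$ is taken to be large.

Call a set of points \emph{independent} if no two are related by $\sim$. Let $P_n$ be the probability that $n$ independent samples from $\mu$ form an independent set. For measurable $F\subseteq\Omega$ define
\[
e(F)=\int_F\mu(F\cap N(v))\,d\mu(v),\qquad
Z_F(\lam)=\sum_{k\ge0}\frac{\lam^k}{k!}\int_{F^k}\mathbf 1_{\{v_1,\dots,v_k\text{ independent}\}}\,d\mu^k .
\]
Let $\bX_F$ be the corresponding Gibbs point process, let $\alpha_F(\lam)=\E|\bX_F|$, and write $\bX=\bX_\Omega$. Throughout, $z=\lam s$. We put
\[
p(z)=s\log Z_\Omega(\lam),\qquad \rho(z)=s\,\alpha_\Omega(\lam)=zp'(z).
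\]
The partition function of the torus lies between $Z_{L-1}(z)$ and $Z_L(z)$, so there $p(z)\to p_d(z)$ as $L\to\infty$.

The pressure predicted by~\eqref{eqMF} is
\[
G(z)=W(z)+\tfrac12W(z)^2 .
\]
We will use that $G'(z)=W(z)/z=e^{-W(z)}$ and $0\le zW'(z)\le1$. Theorems~\ref{thmSpheres} and~\ref{thmCaps} rest on the following two bounds.

\begin{theorem}\label{thmUpper}
Suppose that $\eta\ge0$ satisfies
\begin{equation}\label{eqSuper}
e(F)\ge s\,\mu(F)\,(\mu(F)-\eta)\quad\text{for all measurable }F\subseteq\Omega .
\end{equation}
Then $p(z)\le G(z)+\eta z$ for every $z>0$.
\end{theorem}

\begin{theorem}\label{thmLower}
For each $0<x<b$ there is $c>0$ such that $\rho(z)\ge W(z)-e^{-cd}$ for all $0<z\le e^{xd}$.
\end{theorem}

The second range contains the one we need, since
\begin{equation}\label{eqRange}
0<\kappa\le b .
\end{equation}
This is clear on the torus. On the sphere we have $R(a)=\log(1+a)+a\log(1+1/a)$ and $1/\sin\theta=1+2a$. So $\kappa>0$ follows from $a\log(1+\frac1a)>\frac a{1+a}>\log\frac{1+2a}{1+a}$. Next put $w=\tan(\theta/2)$, so that $a=(1-w)^2/(4w)$. Then
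\[
R(a)+\log w=2\log\frac{1+w}2+\frac{(1-w)^2}{2w}\log\frac{1+w}{1-w}\le-(1-w)+(1-w)=0 .
\]
As $w=\sin\theta/(1+\cos\theta)$, this says that $\kappa\le b$.

\section{An upper bound on the pressure}

\begin{proof}[Proof of Theorem~\ref{thmUpper}]
Fix $\lam$. For $t\in[0,1]$ let
\[
\Psi(t)=\sup\{Z_F(\lam):\mu(F)=t\}.
\]
The function $\Psi$ is nondecreasing and $\Psi(0)=1$. If $D\subseteq F$, then a configuration in $F$ either avoids $D$ or has a point in $D$. Hence
\begin{equation}\label{eqBranch}
Z_F(\lam)\le Z_{F\setminus D}(\lam)+\lam\int_DZ_{F\setminus N(v)}(\lam)\,d\mu(v).
\end{equation}
All these partition functions are at most $e^\lam$, so~\eqref{eqBranch} shows that $\Psi$ is Lipschitz.

Let $\mu(F)=t>0$ and $\delta\in(0,1)$. The degree $\mu(F\cap N(v))$ is at most $s$, and by~\eqref{eqSuper} its average over $v\in F$ is at least $s(t-\eta)$. So the points of $F$ of degree at least $s(t-\eta-\delta)_+$ have measure at least $\delta t$. For $0<h\le\delta t$, take $D$ to be a set of such points of measure $h$. Then~\eqref{eqBranch} gives
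\[
\Psi(t)\le\Psi(t-h)+\lam h\,\Psi\big(t-s(t-\eta-\delta)_+\big).
\]
Letting $h\to0$ and then $\delta\to0$, we obtain
\begin{equation}\label{eqDelay}
\Psi'(t)\le\lam\,\Psi\big(t-s(t-\eta)_+\big)\quad\text{for almost every }t .
\end{equation}

We now construct a supersolution. Put
\[
w(t)=W\big(z(t-\eta)_+\big),\qquad Q(t)=\int_0^tze^{-w(u)}\,du .
\]
Then $Q$ is concave, and $(t-\eta)_+Q'(t)=w(t)$ by the definition of $W$. Concavity gives
\[
Q\big(t-s(t-\eta)_+\big)\le Q(t)-s\,w(t).
\]
Let $K$ be the maximum of $\Psi e^{-Q/s}$ on $[0,1]$. By~\eqref{eqDelay}, for almost every $t$,
\[
\Psi'(t)\le K\lam e^{-w(t)}e^{Q(t)/s}=K\big(e^{Q(t)/s}\big)' .
\]
Integrating, $\Psi(t)-1\le K(e^{Q(t)/s}-1)$ for all $t$. At a point where $\Psi(t)=Ke^{Q(t)/s}$, this reads $K\le1$. Therefore
\[
p(z)=s\log\Psi(1)\le Q(1)\le\eta z+\int_0^1ze^{-W(zu)}\,du=\eta z+G(z). \qedhere
\]
\end{proof}

It remains to find a small $\eta$.

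\begin{lemma}\label{lemSpec}
Condition~\eqref{eqSuper} holds with $\eta=e^{-(\kappa-o(1))d}$.
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the operator $\mathcal Af(v)=\int_{N(v)}f\,d\mu$. It is self-adjoint and $\mathcal A1=s$. Suppose that its eigenvalues are at least $-\eta s$. Separating the constant part of $\mathbf 1_F$ gives
\[
e(F)=\langle\mathbf 1_F,\mathcal A\mathbf 1_F\rangle\ge s\mu(F)^2-\eta s\mu(F),
\]
which is~\eqref{eqSuper}. So we must bound the negative eigenvalues.

On the torus put $\nu=d/2$. The nonconstant characters have eigenvalues of the form $s\,\Gamma(\nu+1)(2/u)^\nu J_\nu(u)$ with $u>0$. The Bessel function $J_\nu$ is positive on $(0,\nu]$ and satisfies $|J_\nu|\le1$~\cite{Watson}. Thus we may take $\eta=\Gamma(\nu+1)(2/\nu)^\nu=O(\sqrt d)\,(2/e)^{d/2}$.

On the sphere, let $C_\ell$ be the Gegenbauer polynomial of degree $\ell$ for the weight $(1-u^2)^{(d-3)/2}$, with $C_\ell(1)=1$. By the Funk--Hecke formula, the eigenvalue $\omega_\ell$ of $\mathcal A$ on harmonics of degree $\ell$ is a positive multiple of
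\[
\int_{\cos\theta}^1C_\ell(u)(1-u^2)^{(d-3)/2}\,du .
\]
So $\omega_\ell\ge0$ if all zeros of $C_\ell$ are below $\cos\theta$. By the three-term recurrence~\cite{Szego}, these zeros are the eigenvalues of a symmetric tridiagonal matrix with zero diagonal and off-diagonal entries $\beta_1,\dots,\beta_{\ell-1}$, where
\[
4\beta_k^2=\frac{4k(k+d-3)}{(2k+d-2)(2k+d-4)}=1-\frac1{(1+2k/d)^2}+O(1/d).
\]
The zeros are therefore at most $2\max_{k<\ell}\beta_k$. Fix $0<a'<a$. Since $1-(1+2a)^{-2}=\cos^2\theta$, we get $\omega_\ell\ge0$ for all $\ell\le a'd$.

For $\ell>a'd$, the multiplicity of $\omega_\ell$ is at least $\binom{d+\ell-2}{\ell}\ge e^{(R(a')-o(1))d}$. The squared Hilbert--Schmidt norm of $\mathcal A$ is $s$, so
\[
|\omega_\ell|/s\le\big(s\,e^{(R(a')-o(1))d}\big)^{-1/2}.
\]
Letting $a'$ tend to $a$ finishes the proof.
\end{proof}

\section{A lower bound on the density}

We use the experiment of~\cite{JJP18}. Sample $\bX$, choose $\bv\in\Omega$ uniformly and independently, and let $\bT$ be the set of points of $N(\bv)$ that are not related to any point of $\bX\setminus N(\bv)$. The next lemma is a variant of~\cite[Lemma~5]{JJP18}.

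\begin{lemma}\label{lemBasic}
For measurable $F\subseteq\Omega$ the following hold.
\begin{enumerate}[label={\rm(\roman*)}]
\item\label{b1} $\alpha_F(\lam)$ is nondecreasing in $\lam$, and $\log Z_F(\lam)\le\lam\mu(F)$.
\item\label{b2} $\alpha_F(\lam)\ge\lam\mu(F)-\lam^2e(F)$.
\item\label{b3} $\rho(z)=\E[\alpha_{\bT}(\lam)]$ and $\rho(z)=z\,\E[1/Z_{\bT}(\lam)]$.
\end{enumerate}
\end{lemma}

\begin{proof}
The derivative of $\alpha_F$ with respect to $\log\lam$ is the variance of $|\bX_F|$. Dropping the indicator in the definition of $Z_F$ gives the second part of~\ref{b1}.

The intensity of $\bX_F$ at $v\in F$ is $\lam\pr[\bX_F\cap N(v)=\emptyset]$. In particular it is at most $\lam$, and so the probability in this formula is at least $1-\lam\mu(F\cap N(v))$. Integrating over $v$ gives~\ref{b2}.

Given $\bv$ and $\bX\setminus N(\bv)$, the set $\bX\cap N(\bv)$ is distributed as $\bX_{\bT}$. Now~\ref{b3} follows from $\rho=\E|\bX\cap N(\bv)|$ and from $\rho=z\,\pr[\bX\cap N(\bv)=\emptyset]$.
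\end{proof}

We also need to know that, unless a set is very small, two random points from it are rarely related.

\begin{lemma}\label{lemGeom}
For each $0<x<b$ there is $c>0$ such that every measurable $T\subseteq N(v)$ satisfies
\[
e(T)\le e^{-3cd}\max\{\mu(T),\,se^{-xd}\}^2 .
\]
\end{lemma}

\begin{proof}
By enlarging $T$ inside $N(v)$ we may assume that $\mu(T)\ge se^{-xd}$. Among sets of a given measure, $e(T)$ is largest for a cap on the sphere~\cite{BT}, and for a ball in $\R^d$ by the Riesz rearrangement inequality~\cite{LL}. Since $L\ge4$, a subset of $N(v)$ in the torus may be regarded as a subset of $\R^d$. So let $T$ be a cap or ball centered at $v$. We must show that two independent uniform points $u_1,u_2\in T$ are related with exponentially small probability.

Let $r_1,r_2$ be their distances from $v$, and let $\xi_1,\xi_2$ be their directions from $v$. The directions are independent uniform unit vectors. For fixed $\delta>0$, the event $\langle\xi_1,\xi_2\rangle>\delta$ therefore has exponentially small probability.

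On the sphere, $e^{-b}\sin\theta=\sqrt{1-\cos\theta}$. Fix $r\in(0,\theta)$ with $\sqrt{1-\cos\theta}<\sin r<e^{-x}\sin\theta$. The cap of radius $r$ is an exponentially small part of $T$, so we may assume that $r_1,r_2\ge r$. Then
\[
\langle u_1,u_2\rangle\le\cos^2r+\langle\xi_1,\xi_2\rangle_+ ,
\]
and $\cos^2r<\cos\theta$, which gives the claim.

In $\R^d$, fix $r$ with $1/\sqrt2<r<e^{-x}$. Again we may assume that $r_1,r_2\in[r,1]$, and then $|u_1-u_2|^2\ge2r^2-2\langle\xi_1,\xi_2\rangle_+$ with $2r^2>1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmLower}]
Take $c$ from Lemma~\ref{lemGeom} and put $K=e^{cd}$. Let $T\subseteq N(v)$ and $\lam'=\min\{\lam,K/\mu(T)\}$. Since $\lam se^{-xd}\le1$, that lemma gives $\lam'^2e(T)\le K^{-3}K^2=1/K$. By parts~\ref{b1} and~\ref{b2} of Lemma~\ref{lemBasic},
\[
\alpha_T(\lam)\ge\alpha_T(\lam')\ge\min\{\lam\mu(T),K\}-1/K .
\]
Let $Y=\min\{\lam\mu(\bT),K\}$. The first identity in~\ref{b3} now gives $\E Y\le\rho+1/K$. By~\ref{b1} we have $1/Z_{\bT}\ge e^{-\lam\mu(\bT)}\ge e^{-Y}-e^{-K}$. The second identity in~\ref{b3} and Jensen's inequality then give
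\[
\rho\ge ze^{-\rho-1/K}-ze^{-K}\ge ze^{-\rho-1/K}-1/K .
\]
Thus $(\rho+1/K)e^{\rho+1/K}\ge z$, which means that $\rho+1/K\ge W(z)$.
\end{proof}

\subsection{The equation of state and the volume of codes}

\begin{proof}[Proof of Theorems~\ref{thmSpheres} and~\ref{thmCaps}]
Fix $x'$ with $x<x'<\kappa$. By~\eqref{eqRange}, Theorem~\ref{thmLower} applies for $z\le e^{x'd}$; let $c$ be the constant it provides. Integrate its conclusion against $dz/z$, starting from $e^{-cd}$, and use $G(z)\le z$ for the initial interval. This gives $p(z)\ge G(z)-O(de^{-cd})$. Together with Theorem~\ref{thmUpper} and Lemma~\ref{lemSpec}, it shows that
\begin{equation}\label{eqTwoSided}
|p(z)-G(z)|\le\delta\qquad\text{for all }z\le e^{x'd},
\end{equation}
where $\delta=e^{-c'd}$ for some $c'>0$. By decreasing $c'$ we may assume that $s\le\delta$. Letting $L\to\infty$, we see that~\eqref{eqTwoSided} also holds for $p_d$.

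As functions of $\log z$, both $p$ and $p_d$ are convex, while $G$ has derivative $W$ and second derivative in $[0,1]$. Compare difference quotients on either side of $\log z$, with step $\sqrt\delta$. We find that $\rho(z)$ and $\rho_d(z)$ equal $W(z)+O(\sqrt\delta)$ for $z\le e^{xd}$. Since $W(z)=O(d)$, this proves Theorem~\ref{thmSpheres} and the first part of Theorem~\ref{thmCaps}.

We turn to $P_n$. Put $r=ns\le xd$ and $h=4\sqrt\delta$. For $r<1$, placing the points one at a time gives
\begin{equation}\label{eqTrivial}
(1-r)^n\le P_n\le1 .
\end{equation}
This settles the case $r\le\sqrt h$. Assume then that $r>\sqrt h$, so that $n$ is exponentially large.

For the upper bound take $z=re^r$, that is, $\lam=ne^r$. We have $P_n\le n!\,\lam^{-n}Z_\Omega(\lam)$. Theorem~\ref{thmUpper} and Stirling's formula give
\[
\frac1n\log P_n\le-\frac r2+\eta e^r+\frac{1+\log n}{n},
\]
and both error terms are exponentially small.

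For the lower bound put $w=r+h$ and $z=we^w$. We have $\E e^{u|\bX|}=Z_\Omega(\lam e^u)/Z_\Omega(\lam)$. Apply Markov's inequality with $u=\pm h/2$, and use~\eqref{eqTwoSided} and the bound $zW'(z)\le1$. Each of the events $s|\bX|\le r$ and $s|\bX|\ge r+2h$ then has probability at most
\[
\exp\big((2\delta-h^2/4)/s\big)\le e^{-2}.
\]
So there is an integer $m$ with $r\le r':=ms\le r+2h$ and $\pr[|\bX|=m]\ge s/2$. Now $P_m=m!\,\lam^{-m}Z_\Omega(\lam)\,\pr[|\bX|=m]$ and $m!\ge(m/e)^m$. Using also $r'\log\frac{r'}{ew}\ge-w$, we get
\begin{align*}
s\log P_m&\ge r'\log\frac{r'}{ew}-r'w+w+\frac{w^2}2-\delta+s\log\frac s2\\
&\ge\frac{w^2}2-r'w-O(h)\ \ge\ -\frac{r^2}2-O\big(h(1+r)\big).
\end{align*}
Since $P_n\ge P_m$, dividing by $r$ gives $\frac1n\log P_n\ge-r/2-O(\sqrt h)$.
\end{proof}

\section{A lower bound on the volume of larger codes}\label{secCount}

We prove Theorem~\ref{thmCount} in both models. Put $\gamma=d^{-10}$ and $\zeta=d^{-50}$. Call a finite graph \emph{$\Delta$-sparse} if its degrees are at most $\Delta$ and any two distinct vertices have at most $\zeta\Delta$ common neighbors.

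We will use the following concentration bound. Let $f$ be a function of independent Bernoulli variables $B_j$ with means $q_j$. Suppose that changing $B_j$ from $0$ to $1$ always decreases $f$ by an amount in $[0,c_j]$, and put $V=\sum_jq_jc_j^2$. Then
\begin{equation}\label{eqConc}
\operatorname{var}(f)\le V,\qquad\pr[f\ge\E f+\tau]\le e^{-\tau^2/(2V)}\quad(\tau>0).
\end{equation}
Indeed, the increments of the Doob martingale have the form $-y(B_j-q_j)$, with $y\in[0,c_j]$ predictable. For $u\ge0$ we have $\E e^{-uy(B_j-q_j)}\le e^{q_ju^2y^2/2}$.

\begin{lemma}\label{lemNibble}
Let $H$ be a $\Delta$-sparse graph on $M$ vertices, where $e^d\le\Delta\le e^{d^2}$ and $M\ge d^{50}\Delta$. Let $1\le k\le(1-6\gamma)\gamma M/\Delta$. Then at least $\frac12(\Delta/\gamma)^k$ independent $k$-sets $I$ have the following property. There is a $(1-\gamma)\Delta$-sparse induced subgraph of $H$, on at least $(1-\gamma-3\gamma^2)M$ vertices, that contains no vertex of $I$ and no neighbor of $I$.
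\end{lemma}

\begin{proof}
Form a set $A$ by including each vertex independently with probability $q=\gamma/\Delta$. Delete $A$ and all its neighbors. Each vertex survives with probability at least $1-q(\Delta+1)\ge1-\gamma-\gamma^2$. Give each vertex one further independent chance of deletion, chosen to make its survival probability exactly $1-\gamma-\gamma^2$. Let $U$ be the set of survivors.

Let $Y$ be a set of at most $y$ vertices, where $y\ge\zeta\Delta$. Apply~\eqref{eqConc} to $f=|Y\cap U|$. Writing $N_H[u]$ for a closed neighborhood, we may take
\[
V=q\sum_{u,u'\in Y}|N_H[u]\cap N_H[u']|+|Y|\le2y+2\gamma\zeta y^2\le\zeta y^2 .
\]
Hence $|Y\cap U|>(1-\gamma)y$ with probability at most $e^{-\gamma^4/(2\zeta)}=e^{-d^{10}/2}$.

Call a vertex $v$ bad if it has more than $(1-\gamma)\Delta$ neighbors in $U$, or more than $(1-\gamma)\zeta\Delta$ common neighbors in $U$ with some other vertex. This involves at most $1+\Delta^2$ nonempty sets $Y$. By Markov's inequality, there are at most $\gamma^2M$ bad vertices with probability $1-o(1)$. By~\eqref{eqConc}, the variance of $|U|$ is at most $qM(\Delta+1)^2+M\le M\Delta$. So $|U|\ge(1-\gamma-2\gamma^2)M$ with probability $1-o(1)$. When both events hold, the survivors that are not bad induce a subgraph of the required size and sparsity.

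We also have $|A|\ge(1-\gamma)qM$ with probability $1-o(1)$. The expected number of edges inside $A$ is at most $\gamma qM/2$, so there are at most $5\gamma qM$ of them with probability at least $9/10$. Thus, with probability at least $1/2$, the set $A$ contains an independent $k$-set with the stated property. A given $k$-set lies in $A$ with probability $q^k$, so there are at least $\frac12q^{-k}$ such sets.
\end{proof}

\begin{lemma}\label{lemSample}
Let $\log\Delta=(\frac12-\frac\eps2)d\log d$ and $M=\lceil\Delta/s\rceil$. Join $M$ independent uniform points of $\Omega$ according to $\sim$. With probability at least $1/2$, this graph has a $(1+\gamma)\Delta$-sparse induced subgraph on at least $(1-\gamma)M$ vertices.
\end{lemma}

\begin{proof}
Put $\ell=d^{-1/2+\eps/4}$. We claim that if $u$ and $v$ are at distance at least $\ell$, then
\begin{equation}\label{eqLens}
\mu(N(u)\cap N(v))\le se^{-\Omega(\ell^2d)}\le\zeta s/4 .
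\end{equation}
On the torus the intersection lies in a ball of radius $\sqrt{1-\ell^2/4}$. On the sphere it lies in a cap of radius $\theta'$, where $\cos\theta'=\cos\theta/\cos(\ell/2)$, so that $\theta-\theta'=\Omega(\ell^2)$. Log-concavity of the sine gives $s_d(\theta')/s_d(\theta)\le(\sin\theta'/\sin\theta)^{d-2}$. This proves~\eqref{eqLens}.

Discard a sample point if another lies within distance $\ell$, if its degree exceeds $(1+\gamma)\Delta$, or if it has more than $\zeta\Delta$ common neighbors with a sample point at distance at least $\ell$. The first event has probability at most $\Delta\ell^{d-1}e^{O(d)}=e^{-\Omega(d\log d)}$. The second has probability at most $e^{-\gamma^2\Delta/3}$, by Chernoff's bound. For the third, the expected number of sample points whose neighborhoods meet that of our point is at most $\Delta e^{O(d)}$. By~\eqref{eqLens} and Chernoff's bound, each contributes probability at most $e^{-\zeta\Delta/6}$. So each point is discarded with probability at most $\gamma/2$, and Markov's inequality completes the proof.
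\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmCount}]
Put $r=ns$. By~\eqref{eqTrivial} we may assume that $r\ge1/2$. Let
\[
k=\lfloor(1-d^{-7})\gamma/s\rfloor,\qquad m=\lceil n/k\rceil,\qquad n'=mk .
\]
Then $\gamma m=r+o(1)$ and $n\le n'\le(1+2\gamma)n$. With $\Delta$ and $M$ as in Lemma~\ref{lemSample}, set
\[
\Delta_i=(1+\gamma)(1-\gamma)^i\Delta,\qquad M_i=(1-\gamma)(1-\gamma-3\gamma^2)^iM .
\]
For $0\le i<m$ we have $\Delta_i\ge\Delta e^{-r-1}\ge e^d$ and $M_i/\Delta_i\ge(1-5d^{-8})/s$.

Suppose that the sample contains the subgraph of Lemma~\ref{lemSample}. Apply Lemma~\ref{lemNibble} $m$ times, fixing one remaining subgraph for each choice of a $k$-set. We obtain at least $\prod_{i<m}\frac12(\Delta_i/\gamma)^k$ sequences of $m$ disjoint $k$-sets whose union is independent. Each union arises from at most $m^{n'}$ sequences.

On the other hand, the expected number of independent $n'$-sets in the sample is $\binom M{n'}P_{n'}\le(eM/n')^{n'}P_{n'}$. Therefore
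\[
P_{n'}\ge2^{-m-1}\prod_{i<m}\Big(\frac{k\Delta_i}{e\gamma M}\Big)^k .
\]
Since $k\Delta_i/(\gamma M)=(1+o(1))(1-\gamma)^i$, this gives
\[
\frac1{n'}\log P_{n'}\ge\frac{m-1}2\log(1-\gamma)-1-o(1)\ge-\frac r2-1-o(1).
\]
The theorem follows from $P_n\ge P_{n'}$ and $n'\le(1+2\gamma)n$.
\end{proof}

\section{Freezing}\label{secFreeze}

Let $\Lambda\subset\R^d$ be a periodic set with $\rho_0$ points per volume $v_d$. Let $C$ be a bounded measurable set such that the cells $y+C$, for $y\in\Lambda$, are pairwise at distance at least $1$. Putting at most one center in each cell shows that
\begin{equation}\label{eqCell}
p_d(z)\ge\rho_0\log\big(1+z\vol(C)/v_d\big).
\end{equation}

This justifies the remark made in the introduction. Suppose that, for some $c>0$ and infinitely many $d$, there are packings of density $e^{cd}2^{-d}$. We may take them to be periodic, at the cost of a factor $2$. Dilate the centers by $e^{c/2}$, and let $C$ be a ball of radius $(e^{c/2}-1)/2$. By~\eqref{eqCell}, $p_d(e^{xd})$ is then exponentially large for a sufficiently large constant $x$, whereas $G(e^{xd})=O(d^2)$.

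For Theorem~\ref{thmFreeze} we need a dense lattice with large cells. The density in the next lemma is slightly weaker than in~\cite{Klartag}. We repeat Klartag's argument because the bound~\eqref{eqShell} has to be extracted from it.

\begin{lemma}\label{lemLattice}
There is a lattice $\Lambda\subset\R^d$ with minimum distance at least $1$ and $v_d/\det\Lambda\ge d^{2-o(1)}$, such that
\begin{equation}\label{eqShell}
\sum_{y\in\Lambda,\ 0<|y|\le3/2}e^{-d(|y|^2-1)}\le d^{130}.
\end{equation}
\end{lemma}

\begin{proof}
Take a Haar-random lattice of covolume $v_d$. By Siegel's mean value theorem~\cite{Siegel}, the expected sum of a nonnegative function over its nonzero points is $1/v_d$ times the integral of the function. Nonzero points come in pairs, so with probability at least $1/2$ there are none in the closed unit ball. Let $\Gamma$ be the lattice conditioned on this event. For $f\ge0$, the substitution $|y|=e^{u/d}$ gives
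\begin{equation}\label{eqSiegel}
\E\sum_{y\in\Gamma\setminus\{0\}}f(|y|)\le2\int_0^\infty f(e^{u/d})e^u\,du .
\end{equation}

Put $\beta=d^{-1/4}$, $h=\log(d^2/\log d)$ and $t_0=8h/d^2$. Let $B_t$ be an independent standard Brownian motion in the space of symmetric $d\times d$ matrices with the Hilbert--Schmidt inner product. This space has dimension $D=d(d+1)/2$. Define
\[
A_0=I,\qquad dA_t=\Pi_t\,dB_t .
\]
Here a point $y\in\Gamma$ is a \emph{contact} if $\langle A_ty,y\rangle=1$, and $\Pi_t$ is the orthogonal projection onto the matrices $S$ with $\langle Sy,y\rangle=0$ for all contacts $y$. We stop at the time $\tau$ when $\|A_t-I\|_{\rm op}$ first reaches $\beta$, or at $t_0$ if that is earlier.

Only the finitely many points with $|y|\le e^{\beta}$ can become contacts, and a contact stays a contact. So the process is a concatenation of finitely many Brownian motions, and $\langle A_ty,y\rangle\ge1$ for all nonzero $y\in\Gamma$ at all times. Given $\Gamma$, for each fixed $y\in\R^d$ the process $\langle A_ty,y\rangle$ is a continuous martingale. Its quadratic variation up to time $\tau$ is at most $t_0|y|^4$. We use this fact three times.

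First, apply the Gaussian maximal inequality to each point of a $\frac14$-net of $S_{d-1}$ of size at most $9^d$. This gives $\pr[\tau<t_0]\le2\cdot9^de^{-\beta^2/(8t_0)}=o(1)$.

Second, a lattice point with $|y|=e^{u/d}\le e^\beta$ becomes a contact with probability at most
\[
\exp\Big(-\frac{(1-|y|^{-2})^2}{2t_0}\Big)\le\exp\Big(-\frac{(1-\beta)^2u^2}{4h}\Big).
\]
By~\eqref{eqSiegel}, the expected number of contacts at time $\tau$ is $O(\sqrt h\,e^h)=o(D)$. The rank of $\Pi_t$ is at least $D$ minus the number of contacts.

Let $Y=-\frac12\log\det A_\tau$. For a symmetric matrix $S$ of unit norm we have $\operatorname{tr}(A_t^{-1}SA_t^{-1}S)\ge(1+\beta)^{-2}$. It\^o's formula therefore gives
\[
\E Y\ge\frac1{4(1+\beta)^2}\,\E\int_0^\tau\operatorname{rank}\Pi_t\,dt\ge(1-o(1))\frac{t_0D}4=(2-o(1))\log d .
\]
Since $Y\le d$ always, we have $Y\ge\E Y-1$ with probability at least $1/(d+1)$. The lattice $\Lambda=A_\tau^{1/2}\Gamma$ has minimum distance at least $1$, and $v_d/\det\Lambda=e^Y$.

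Third, every point in the sum~\eqref{eqShell} comes from some $y\in\Gamma$ with $|y|=e^{u/d}\le2$. For such a point the exponential martingale gives
\[
\E\big[e^{-d(\langle A_\tau y,y\rangle-1)}\,\big|\,\Gamma\big]\le e^{-d(|y|^2-1)+d^2t_0|y|^4/2}\le e^{-2u+64h}.
\]
By~\eqref{eqSiegel}, the sum has expectation at most $2d^{128}$. So~\eqref{eqShell} fails with probability at most $2/d^2<1/(d+1)$, and some outcome has all the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmFreeze}]
Take $\Lambda$ from Lemma~\ref{lemLattice} and let $\Lambda'=(1+1/d)\Lambda$. This lattice has $\rho_0\ge d^{2-o(1)}$ points per volume $v_d$. Put $\sigma=1/(\sqrt d\log d)$ and
\[
C=\Big\{u\in\R^d:\ |u|\le\sigma,\ \ \frac{|\langle u,y\rangle|}{|y|}\le\frac{|y|-1}2\ \text{ for all }y\in\Lambda'\setminus\{0\}\Big\}.
\]
Projecting onto the line through two points of $\Lambda'$ shows that their cells are at distance at least $1$.

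Let $u$ be uniform in the ball of radius $\sigma$. Its component in a fixed direction exceeds $t$ in absolute value with probability at most $2e^{-dt^2/(2\sigma^2)}$. For nonzero $y\in\Lambda$ put $j=1+d(|y|-1)\ge1$. The constraint coming from $(1+1/d)y$ allows a component of at least $j/(2d)$. It holds automatically if $|y|>3/2$. Otherwise $d(|y|^2-1)\le3j$, and the constraint fails with probability at most
\[
2e^{-j^2(\log d)^2/8}\le2d^{-131}e^{-3j}\le2d^{-131}e^{-d(|y|^2-1)} .
\]
By~\eqref{eqShell} these probabilities sum to at most $1/2$. Hence $\vol(C)\ge\frac12\sigma^dv_d$, and~\eqref{eqCell} yields
\[
p_d(z)\ge\rho_0\big(\log z-\tfrac12d\log d-d\log\log d-1\big).
\]
In the range of the theorem the right side is at least $\rho_0\log z/\log d$. Finally, $p_d(1)\le1$ by Lemma~\ref{lemBasic}\ref{b1}, so convexity gives
\[
p_d(z)\le1+\rho_d(z)\log z .
\]
The last two inequalities show that $\rho_d(z)\ge\rho_0/\log d-1\ge d^{2-o(1)}$.
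\end{proof}

\end{document}
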